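\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ER}{\operatorname{ER}}
\newcommand{\tw}{\operatorname{tw}}

\title{Sharp bounds for hypergraph canonical Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The canonical Ramsey theorem of Erd\H{o}s and Rado says that if $N$ is large, then any colouring of the $k$-subsets of $[N]$, with arbitrarily many colours, follows one of $2^k$ canonical patterns on some set of $t$ vertices. It has been known since the work of Lefmann and R\"odl and of Shelah in the 1990s that the least such $N$ is a tower of height $k-1$ whose top grows polynomially in $t$. The exponent of this growth was only known to lie between $2$ and $6k$.

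We determine the top of the tower up to a constant factor for every $k\ge3$. It is $\Theta(t^{(k+1)/2}\log t)$ when $k$ is odd and $\Theta(t^{(k+2)/2})$ when $k$ is even. Both the lower and the upper bound are new for every $k\ge 3$.
\end{abstract}

\section{Introduction}\label{sec-intro}

Ramsey's theorem guarantees a large monochromatic clique in any colouring of a sufficiently large complete $k$-uniform hypergraph, provided that the number of colours is fixed in advance. In 1950, Erd\H{o}s and Rado \cite{ER50} found out what happens if this assumption is dropped. There are then $2^k$ unavoidable patterns, each specified by the positions within an edge on which its colour depends.

\begin{definition}\label{def-canonical}
Let $\chi$ be a colouring of the $k$-subsets of $[N]$, and let $J\subseteq[k]$. A set $T\subseteq[N]$ is \emph{$J$-canonical} if for all $x_1<\dots<x_k$ and $y_1<\dots<y_k$ in $T$,
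$$\chi(\{x_1,\dots,x_k\})=\chi(\{y_1,\dots,y_k\})\quad\Longleftrightarrow\quad x_i=y_i\text{ for all }i\in J.$$
It is \emph{canonical} if it is $J$-canonical for some $J$. The \emph{Erd\H{o}s-Rado number} $\ER^{(k)}(t)$ is the least $N$ such that every colouring of the $k$-subsets of $[N]$ has a canonical set of size $t$.
\end{definition}

The canonical Ramsey theorem asserts that $\ER^{(k)}(t)$ is finite, and the basic quantitative problem of the area is to find how it grows with $t$. Define the tower functions by $\tw_0(x)=x$ and $\tw_{i+1}(x)=2^{\tw_i(x)}$. For graphs, Lefmann and R\"odl \cite{LR95} proved that
\begin{equation}\label{eq-graphs}
2^{\Omega(t^2)}\le\ER^{(2)}(t)\le2^{O(t^2\log t)}.
\end{equation}
For $k\ge3$ they obtained the lower bound $\tw_{k-1}(\Omega_k(t^2))$, and an upper bound with one more exponential. Shelah \cite{Sh96} removed this exponential by showing that $\ER^{(k)}(t)\le\tw_{k-1}(O_k(t^{8(2k-1)}))$. Much later, Reiher, R\"odl, Sales, Sames, and Schacht \cite{RRSSS} gave another proof with a smaller exponent, so that the best known bounds were
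\begin{equation}\label{eq-known}
\tw_{k-1}\big(\Omega_k(t^2)\big)\le\ER^{(k)}(t)\le\tw_{k-1}\big(O_k(t^{6k})\big).
\end{equation}
In particular, these bounds do not tell us whether the exponent of $t$ depends on $k$ at all.

Sharp estimates have recently been found for several relatives of $\ER^{(k)}(t)$. Complete bipartite graphs were treated by Dob\'ak and Mulrenin \cite{DM} and by Gishboliner, Milojevi\'c, Sudakov, and Wigderson \cite{GMSW}. Following work of Az\'ocar Carvajal, Santos, and Schacht \cite{CSS} on partite hypergraphs, Gvozdi\'c, Hunter, Milojevi\'c, and Sudakov \cite{GHMS} settled the tripartite case, as well as several regimes of the off-diagonal problem for graphs. In this paper we return to the original problem, and close the gap in \eqref{eq-known} for all $k\ge3$. The answer depends on the parity of $k$. Let
$$f_k(t)=\begin{cases}t^{(k+1)/2}\log t&\text{if $k$ is odd,}\\ t^{(k+2)/2}&\text{if $k$ is even.}\end{cases}$$

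\begin{theorem}\label{thm-main}
For every integer $k\ge3$ there are constants $c,C>0$ such that for all sufficiently large $t$,
$$\tw_{k-1}\big(cf_k(t)\big)\le\ER^{(k)}(t)\le\tw_{k-1}\big(Cf_k(t)\big).$$
\end{theorem}

For example,
$$\ER^{(3)}(t)=2^{2^{\Theta(t^2\log t)}}\qquad\text{and}\qquad\ER^{(4)}(t)=2^{2^{2^{\Theta(t^3)}}}.$$
Thus the logarithmic factor whose necessity is still undecided in \eqref{eq-graphs} is really present for triples. The theorem also separates canonical Ramsey numbers from multicolour ones. A canonical $t$-set that is not monochromatic uses at least $t-1$ colours, so $\ER^{(k)}(t)$ is at least the $(t-2)$-colour Ramsey number of $K_t^{(k)}$. This Ramsey number is at most $\tw_{k-1}(O_k(t^2\log t))$ by \cite{ER52}, and so for $k\ge4$ it is far smaller than $\ER^{(k)}(t)$.

Both halves of the proof pass through an auxiliary problem, in which every colour points to some locations on the line. We write $e<v$ if all elements of the set $e$ are smaller than $v$, and define $v<e$ similarly.

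\begin{definition}\label{def-marks}
Let $\chi$ be a colouring of the $j$-subsets of $[N]$. A \emph{mark} is a function $\tau$ from the set of colours to $\mathbb R$. A set $T\subseteq[N]$ is \emph{forward-homogeneous} for $\tau$ if either $\tau(\chi(e))<v$ for all $j$-sets $e\subseteq T$ and all $v\in T$ with $e<v$, or $\tau(\chi(e))>v$ for all such $e$ and $v$. It is \emph{backward-homogeneous} if the same holds with $v<e$ in place of $e<v$.

We denote by $\ER^{(j)}(t,r)$ the least $N$ such that for every colouring of the $j$-subsets of $[N]$ and any $r$ marks, some canonical set of size $t$ is forward-homogeneous for all the marks.
\end{definition}

Clearly $\ER^{(k)}(t,0)=\ER^{(k)}(t)$. We will see that, at the price of one exponential, the uniformity can be lowered by one in exchange for an additional mark. We will also prove a stepping-up result that performs this exchange in reverse. This leaves a problem about graphs with $k-2$ marks, which we solve up to a constant in the exponent.

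\begin{theorem}\label{thm-marked}
For every fixed integer $k\ge3$, it holds that $\ER^{(2)}(t,k-2)=2^{\Theta(f_k(t))}$.
\end{theorem}

The shape of $f_k$ can be explained as follows. The set we seek in Theorem \ref{thm-marked} has to satisfy $k$ conditions, one for each endpoint of an edge and one for each mark. We may try to build it from left to right or from right to left. It turns out that at any given moment each condition obstructs only one of these two directions, where it costs a factor of $t$ in the exponent. The best colourings therefore divide the conditions evenly between the directions. If $k$ is odd, then one condition is left over, and it is worth a factor of $\log t$.

Our arguments build on several earlier ideas. The reduction of the uniformity is the ramification argument of Erd\H{o}s and Rado \cite{ER52}. Shelah \cite{Sh96} already combined it with auxiliary functions recording the point beyond which a colour stops depending on a vertex, and dealt with these functions at a polynomial cost after descending to uniformity one. Marks are a version of his functions. The gain comes from making them depend only on the colour, and from stopping at uniformity two, where both directions are available. Popular colours are handled as by Lefmann and R\"odl \cite{LR95} (see also \cite[Section 2]{GHMS}). The lower bound uses the binary tree from the stepping-up lemma of Erd\H{o}s, Hajnal, and Rado \cite{EHR}, which was adapted to a different canonisation problem in \cite{RRSSS}.

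\subsection{Paper organisation}

Section \ref{sec-upper} contains the upper bounds in Theorems \ref{thm-main} and \ref{thm-marked}, and Section \ref{sec-lower} contains the lower bounds. In each of them we first show how to change the uniformity and then treat graphs. We discuss the remaining case $k=2$ in Section \ref{sec-concl}.

\section{Upper bounds}\label{sec-upper}

We begin with notation that is used throughout the paper. Logarithms are to base $2$, and $xy$ stands for the pair $\{x,y\}$. Given a sequence $(v_i)$ and a set of indices $e$, we write $v_e=\{v_i:i\in e\}$.

We identify the set of strings $[m]^d$, ordered lexicographically, with $[m^d]$. For distinct strings $x,y$, let $\delta(x,y)\in[d]$ be the first coordinate in which they differ. For a real $\theta$, the \emph{block} $B_\theta(x)$ consists of the strings that agree with $x$ in all coordinates $i\le\theta$. Blocks are intervals, and a string $y\ne x$ lies in $B_\theta(x)$ if and only if $\delta(x,y)>\theta$. For $x<y<z$ we have
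\begin{equation}\label{eq-delta}
\delta(x,z)=\min\{\delta(x,y),\delta(y,z)\},\qquad\text{and}\qquad\delta(x,y)\ne\delta(y,z)\ \text{ if }m=2.
\end{equation}

\subsection{Stepping down}

\begin{proposition}\label{prop-down}
Let $j\ge2$ and $r\ge0$ be fixed, let $t$ be sufficiently large, and suppose that $n=\ER^{(j)}(t,r+1)$ is finite. Then $\ER^{(j+1)}(t,r)\le2^{n^{2j+4}}$.
\end{proposition}

\begin{proof}
Let $D=n^{2j+4}$, and let $\chi$ be a colouring of the $(j+1)$-subsets of $[2]^D$ with marks $\tau_1,\dots,\tau_r$. For a colour $\gamma$ and a vertex $w$, let $\sigma_s(\gamma,w)$ be the least $i\in\{0,\dots,D\}$ with $\max B_i(w)<\tau_s(\gamma)$, or $D+1$ if there is none. If $z>w$ and $a=\delta(w,z)$, then $\max B_a(w)<z\le\max B_{a-1}(w)$. Hence
\begin{equation}\label{eq-sigma}
\sigma_s(\gamma,w)<a\ \Longrightarrow\ \tau_s(\gamma)>z,\qquad\qquad\sigma_s(\gamma,w)>a\ \Longrightarrow\ \tau_s(\gamma)<z.
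\end{equation}

Put $S_0=[2]^D$. For $i=1,\dots,n$ in turn, let $v_i=\min S_{i-1}$, and classify the vertices $w\in S_{i-1}\setminus\{v_i\}$ according to
\begin{itemize}
\item[(a)] the value of $\delta(v_i,w)$;
\item[(b)] the values of $\sigma_s(\chi(v_e\cup\{w\}),w)$ for all $s\in[r]$ and all $j$-sets $e\subseteq[i]$;
\item[(c)] which $(j+1)$-subsets of $\{v_1,\dots,v_i,w\}$ have equal colours.
\end{itemize}
Let $S_i$ be a largest class. Since $n\ge t$ is large, the number of classes is at most
$$D\cdot(D+2)^{rn^j}\cdot2^{\binom{n+1}{j+1}^2}\le2^{n^{2j+2}-1}.$$
Thus $|S_i|\ge2^{D-in^{2j+2}}$, and we can fix a vertex $w^*\in S_n$. Let $a_i=\delta(v_i,w^*)$. For $i<l$ we have $\delta(v_i,v_l)=a_i$ by (a), and so $a_i<a_l$ by \eqref{eq-delta}.

Now colour the $j$-subsets of $\{a_1,\dots,a_n\}$ by giving $a_e$ the colour $\gamma_e=\chi(v_e\cup\{w^*\})$. We define $r+1$ marks for this colouring. For $s\in[r]$, let $\tau'_s(\gamma)=\sigma_s(\gamma,w^*)$. Let $\tau'_0(\gamma)=a_i$, where $i$ is the least index such that $\gamma$ appears as a colour of $\chi$ on $\{v_1,\dots,v_i\}$, and let $\tau_0'(\gamma)=D+1$ if there is no such index. Definition \ref{def-marks} depends only on the relative order of vertices and marks. So there is a $t$-set $I\subseteq[n]$ such that $a_I$ is $J$-canonical for some $J\subseteq[j]$ and forward-homogeneous for $\tau'_0,\dots,\tau'_r$. We claim that $v_I$ is the set we need.

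Let $e\subseteq I$ be a $j$-set and let $i,l\in I$ satisfy $e<i<l$. Since $v_i,w^*\in S_{i-1}$, condition (b) gives $\sigma_s(\chi(v_e\cup\{v_i\}),v_i)=\tau'_s(\gamma_e)$ for $s\in[r]$. For each $s$, this number is either always smaller or always larger than $a_i=\delta(v_i,v_l)$. By \eqref{eq-sigma}, the set $v_I$ is forward-homogeneous for $\tau_s$.

To see that $v_I$ is canonical, suppose first that $\tau'_0(\gamma_e)<a_i$ for all $e<i$ in $I$. Then $\gamma_e$ appears on $\{v_1,\dots,v_{i-1}\}$, so (c) gives $\chi(v_e\cup\{v_i\})=\gamma_e$, and $v_I$ is $J$-canonical. Otherwise $\tau'_0(\gamma_e)>a_i$ for all $e<i$ in $I$. Then $\gamma_e$ does not appear on $\{v_1,\dots,v_{i-1}\}$, and by (c) neither does $\chi(v_e\cup\{v_i\})$. So edges in $v_I$ with different last vertices have different colours. By (c) again, $v_e\cup\{v_i\}$ and $v_{e'}\cup\{v_i\}$ have the same colour exactly when $\gamma_e=\gamma_{e'}$. Hence $v_I$ is $(J\cup\{j+1\})$-canonical.
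\end{proof}

\subsection{Finding canonical sets in marked graphs}

\begin{proposition}\label{prop-graph-upper}
For every fixed integer $k\ge3$, it holds that $\ER^{(2)}(t,k-2)\le2^{O(f_k(t))}$.
\end{proposition}

The proof repeatedly picks a vertex and passes to a set of vertices on one side of it. We measure time by the number of halvings that the current set has undergone. Each of the $k$ conditions then has a characteristic time scale. If this scale is at most $g$, we can afford to settle the condition within a step that takes time $O(g)$. If it is much larger than $tg$, then the condition keeps its other outcome during $t$ such steps. So we need a direction and a window of scales, roughly from $g$ to $tg$, which none of the relevant conditions occupies. The pigeonhole principle provides one.

\begin{proof}[Proof of Proposition \ref{prop-graph-upper}]
Let $r=k-2$ and $h=\lfloor k/2\rfloor$. Let $K$ be an integer that is large in terms of $k$, and let $t$ be large in terms of $K$. Put
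$$G=K\lceil\log t\rceil,\qquad g_0=\begin{cases}G&\text{if $k$ is odd,}\\K&\text{if $k$ is even,}\end{cases}\qquad g_u=(Kt)^ug_0,\qquad D=g_{h+1}.$$
Then $D=O_k(f_k(t))$. Since $h\ge1$, and $h\ge2$ when $k$ is even, we have
\begin{equation}\label{eq-D}
K^2t^2G\le D\le2^G/100.
\end{equation}
A \emph{window} is one of the intervals
$$W_u=(g_u,g_{u+1}]\quad(0\le u\le h),\qquad\qquad W'_p=(pg_0,2^{p-1}g_1]\quad(p\ge1,\ 2^{p-1}g_1\le D),$$
where $u$ and $p$ are integers. The second family serves to avoid a logarithmic loss for even $k$. Every window $(g,g']$ satisfies $g\ge K$ and $Ktg\le g'\le D$. Summing over all windows gives
\begin{equation}\label{eq-sums}
\sum2^{-g}\le(h+3)2^{-K}\qquad\text{and}\qquad\sum\frac g{g'}\le\frac{h+5}{Kt}.
\end{equation}

Let $\chi$ be a colouring of the pairs of $[2^D]$ with marks $\tau_1,\dots,\tau_r$. Call a $t$-set \emph{good} if it is canonical and forward-homogeneous for all the marks. We build sets $[2^D]=S_0\supseteq S_1\supseteq\cdots$ with $|S_n|=2^{D-n}$, and refer to the index as \emph{time}. A step that starts at time $n$ and has \emph{duration} $d$ selects a \emph{pivot} in $S_n$ and defines $S_{n+1},\dots,S_{n+d}$, so that the pivot is not in $S_{n+d}$. The next step then starts at time $n+d$. We stop as soon as the time is at least $D/2$. All durations will be at most $D/4$.

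\medskip\noindent\textbf{Parameters of a pair.}
Suppose that a step is about to start at time $n<D/2$, and write $S=S_n$. The \emph{depth} of a set $A\subseteq S$ is $\log(|S|/|A|)$, which is infinite if $A$ is empty. To each pair $x<y$ in $S$, with colour $\gamma=\chi(xy)$, we assign \emph{right parameters} $\rho_0,\dots,\rho_r$ and \emph{left parameters} $\lambda_0,\dots,\lambda_r$ as follows.
\begin{itemize}
\item $\rho_0$ is the depth of $\{z\in S:z>x,\ \chi(xz)=\gamma\}$, and $\lambda_0$ is the depth of $\{z\in S:z<y,\ \chi(zy)=\gamma\}$.
\item If $s\in[r]$ and $\tau_s(\gamma)\le\max S$, then $\lambda_s=0$, and $\rho_s$ is the depth of $S\cap[y,\tau_s(\gamma)]$. This set is empty if $\tau_s(\gamma)<y$.
\item If $s\in[r]$ and $\tau_s(\gamma)>\max S$, we say that the $s$-th mark is \emph{outside}. Then $\rho_s=0$, and $\lambda_s$ is the least $i\in[n]$ with $\tau_s(\gamma)\le\max S_{n-i}$, or $\infty$ if there is none.
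\end{itemize}
Note that at most $r+2=k$ of the parameters of a pair are non-zero.

The \emph{signature} of the pair with respect to a window $(g,g']$ records which of its parameters are at most $g$ and which of its marks are outside. A \emph{kind} consists of a direction (right or left), a window, and a signature. There are at most $8^k$ kinds for each window. Most steps will be assigned a kind. The pair $x<y$ is \emph{suitable} for a kind $\kappa$ with window $W$ if its signature with respect to $W$ is that of $\kappa$, and
\begin{itemize}
\item if $\kappa$ is a right kind, then no right parameter lies in $W$, and $\chi(xy)\ne\chi(vy)$ for the pivot $v$ of every earlier step of kind $\kappa$;
\item if $\kappa$ is a left kind, then no left parameter lies in $W$, and $\chi(xy)\ne\chi(xv)$ for the pivot $v$ of every earlier step of kind $\kappa$.
\end{itemize}

\medskip\noindent\textbf{The steps.}
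If some pair $x<y$ has $\rho_0\le G$, we make a \emph{popular step}, which has no kind. Its pivot is $x$ and its duration is $2G$. At least $2^{-G}|S|$ vertices $z>x$ of $S$ satisfy $\chi(xz)=\gamma$, where $\gamma=\chi(xy)$. At least $(2^{-G}|S|-r)/(r+1)\ge2^{-2G}|S|$ of them lie in a single component of $\mathbb R\setminus\{\tau_1(\gamma),\dots,\tau_r(\gamma)\}$, and we choose $S_{n+2G}$ among these. Here and below, the sets that we do not specify are chosen arbitrarily, subject to being nested and of the right size.

Otherwise, we take a kind $\kappa$, with window $(g,g']$, for which at least $2^{-g}|S|^2$ pairs are suitable. Claim \ref{claim-kind} below shows that there is one. We make a \emph{step of kind $\kappa$}, of duration $5g$, as follows. Consider the sets
\begin{equation}\label{eq-forbidden}
\{z\in S:\chi(vz)=\chi(v'v'')\}\qquad\text{and}\qquad S\cap[v'',\tau_s(\chi(v'v''))],
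\end{equation}
where $s\in[r]$, and $v$ and $v'<v''$ are any earlier pivots. Call a vertex \emph{forbidden} if it lies in one of these sets whose size is at most $2^{-g'/2}|S|$. As $g'\ge Ktg$ and $D$ is at most polynomial in $t$, there are at most $2D^3\cdot2^{-g'/2}|S|\le2^{-g-1}|S|$ forbidden vertices.

If $\kappa$ is a right kind, we can therefore choose a pivot $x$ that is not forbidden and forms a suitable pair with at least $2^{-g-1}|S|$ vertices $y>x$. If the signature says that $\rho_0\le g$, then these pairs have at most $2^g$ colours, and we keep only the vertices $y$ that give the most frequent one. In either case, we then cut $S$ into $2^{g+1}$ equal parts, each consisting of consecutive elements, and keep only the vertices $y$ in the part that contains most of them. At least $2^{-3g-2}|S|\ge2^{-4g}|S|$ vertices remain, and we choose $S_{n+4g}$ among them.

If $\kappa$ is a left kind, we choose a pivot $y$ that is not forbidden and forms a suitable pair with at least $2^{-g-1}|S|$ vertices $x<y$. If the signature says that $\lambda_0\le g$, we keep only the vertices $x$ that give the most frequent colour. Again we choose $S_{n+4g}$ among the remaining vertices.

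\begin{claim}\label{claim-kind}
If every pair in $S$ has $\rho_0>G$, then for some kind, with window $(g,g']$, at least $2^{-g}|S|^2$ pairs are suitable.
\end{claim}

\begin{proof}
Call a step \emph{long} if its duration is at least $g_1$. Call a pair $x<y$ \emph{exceptional} if one of the following holds:
\begin{itemize}
\item[(E1)] $\chi(xy)=\chi(xv)$ for some earlier pivot $v$;
\item[(E2)] $\lambda_0>G$, and $\chi(xy)=\chi(vy)$ for some earlier pivot $v$;
\item[(E3)] for some integer $p\ge1$ we have $\lambda_0>pg_0$, and $\chi(xy)=\chi(vy)$ for the pivot $v$ of one of the last $2^p$ long steps.
\end{itemize}
In (E1), each choice of $x$ and $v$ leaves at most $2^{-G}|S|$ options for $y$. In (E2) and (E3), each choice of $y$ and $v$ leaves at most $2^{-G}|S|$ and $2^{-pg_0}|S|$ options for $x$, respectively. By \eqref{eq-D}, the number of exceptional pairs is at most
$$\Big(2D\cdot2^{-G}+\sum_{p\ge1}2^{p-pg_0}\Big)|S|^2\le\frac{|S|^2}{10}.$$
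So at least $|S|^2/4$ pairs are not exceptional. By \eqref{eq-sums}, the sum of $2^{-g}$ over all kinds is less than $1/4$. It is thus enough to show that every non-exceptional pair is suitable for some kind.

Suppose that a non-exceptional pair $x<y$, of colour $\gamma$, is suitable for no kind. Since (E1) fails, every window contains one of its left parameters.

We next show that each of $W_1,\dots,W_h$ contains one of its right parameters. Suppose that $W_u$ does not, where $u\ge1$, and let $\kappa$ be the right kind with window $W_u$ and with the signature of $xy$. Then some earlier step of kind $\kappa$, starting at time $n'$, has a pivot $v$ with $\chi(vy)=\gamma$. The pair $vy$ was suitable for $\kappa$ at time $n'$. Hence the marks of $\gamma$ that are outside now were already outside at time $n'$, and so
$$\lambda_s=0\quad\text{or}\quad\lambda_s>n-n'\qquad\text{for every }s\in[r].$$
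The step of $v$ was long, so there is a $p\ge1$ with $2^{p-1}g_1\le n-n'<2^pg_1$, and this step is one of the last $2^p$ long steps. Since (E3) fails, $\lambda_0\le pg_0$. But then the window $W'_p$ contains no left parameter, a contradiction.

We have found $h+1$ left parameters, one in each of the disjoint windows $W_0,\dots,W_h$, and $h$ right parameters, one in each of $W_1,\dots,W_h$. If $k$ is even, this gives $k+1$ non-zero parameters, which is impossible. If $k$ is odd, then these $2h+1=k$ parameters are all the non-zero ones, and they must include $\lambda_0$. It follows that $\lambda_0>g_0=G$ and that $W_0$ contains no right parameter. Since (E2) fails, the pair is suitable for a right kind with window $W_0$, again a contradiction.
\end{proof}

The process is therefore well defined. We now show that frequent steps of a single kind produce a good set.

\begin{claim}\label{claim-run}
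Suppose that $t$ steps of the same kind, with window $(g,g']$, start at times $n_1<\dots<n_t\le n_1+g'/2$. Then their pivots $v_1,\dots,v_t$ form a good set.
\end{claim}

\begin{proof}
The sequence $v_1,\dots,v_t$ is increasing for a right kind and decreasing for a left kind. For $i<l$, the pair $v_iv_l$ was suitable at time $n_i$, and its parameters will always refer to that time. Each parameter belonging to the direction of the kind is either at most $g$ for all these pairs, or larger than $g'$ for all of them. Observe also that for $i<l$,
\begin{equation}\label{eq-small}
\text{a set of depth larger than $g'$ at time $n_i$ has at most $2^{-g'/2}|S_{n_l}|$ elements.}
\end{equation}

We first check that the set is canonical. The suitability of $v_jv_l$ gives $\chi(v_iv_l)\ne\chi(v_jv_l)$ for all $i<j<l$. Consider $\rho_0$ for a right kind and $\lambda_0$ for a left kind. If this parameter is at most $g$, then for $i<l$ the colour $\chi(v_iv_l)$ depends only on $i$, so the set is $\{1\}$-canonical or $\{2\}$-canonical. If it is larger than $g'$, then $\chi(v_iv_l)$ does not appear on $\{v_1,\dots,v_{l-1}\}$, as otherwise $v_l$ would have been forbidden by \eqref{eq-forbidden} and \eqref{eq-small}. In this case all pairs have distinct colours, and the set is $\{1,2\}$-canonical.

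Now fix $s\in[r]$ and let $i<j<l$. For a right kind, we have to compare $\tau=\tau_s(\chi(v_iv_j))$ with $v_l$. If $\rho_s\le g$, then either the mark is outside, or $[v_j,\tau]$ contains at least $2^{-g}|S_{n_i}|$ elements of $S_{n_i}$. The interval $[v_j,v_l]$ contains at most $2^{-g-1}|S_{n_i}|$ of them, so $\tau>v_l$ either way. If $\rho_s>g'$, then by \eqref{eq-small} all vertices of $S_{n_l}\cap[v_j,\tau]$ were forbidden at time $n_l$, so $\tau<v_l$.

For a left kind, we have to compare $\tau=\tau_s(\chi(v_lv_j))$ with $v_i$. If $\lambda_s\le g$, then since $n_j\ge n_i+5g$,
$$\tau\le\max S_{n_j-g}\le\max S_{n_i+4g}<v_i.$$
If $\lambda_s>g'$, then $\tau>\max S_{n_i}\ge v_i$, because $n_j-n_i\le g'$. In every case the outcome depends only on the kind and on $s$, as required.
\end{proof}

\medskip\noindent\textbf{Counting the time.}
Suppose that there is no good set. The pivot of a popular step lies below all later pivots and is joined to them in a single colour $\gamma$. Moreover, each $\tau_s(\gamma)$ lies strictly below all later pivots or strictly above all of them. Among $2^rt^2$ popular steps, some $t^2$ would agree on these $r$ alternatives, and $t$ of those would have colours $\gamma$ that are all equal or all distinct. Their pivots would form a good set. So the popular steps have total duration at most $2^{r+1}t^2G$, which is at most $D/8$ by \eqref{eq-D}.

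Next, fix a kind with window $(g,g']$. The interval $[0,D/2)$ is covered by at most $2D/g'$ intervals of length $g'/2$, and by Claim \ref{claim-run} fewer than $t$ steps of this kind start in each. The total duration of these steps is thus at most $10tDg/g'$. By \eqref{eq-sums}, the sum of this quantity over all kinds is at most $8^k\cdot10(h+5)D/K\le D/8$.

Altogether the steps last at most $D/4$. This is impossible, as the process runs until time $D/2$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm-main} and \ref{thm-marked}]
The upper bound in Theorem \ref{thm-marked} is Proposition \ref{prop-graph-upper}. Since $\tw_i(x)^c\le\tw_i(cx)$ for positive integers $i,c$ and $x\ge2$, Proposition \ref{prop-down} and induction now give $\ER^{(j)}(t,k-j)\le\tw_{j-1}(O_k(f_k(t)))$ for $j=2,\dots,k$. The case $j=k$ is the upper bound in Theorem \ref{thm-main}.
\end{proof}

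\section{Lower bounds}\label{sec-lower}

When stepping down, we were free to always move to the right. A construction must defeat both directions at every level of the tower, and this is why we need backward-homogeneity.

\begin{definition}\label{def-obstruction}
Let $r_-,r_+\ge0$ be integers and let $r=r_-+r_+$. A $j$-uniform \emph{$(r_-,r_+,t)$-obstruction} on $N$ vertices is a colouring of the $j$-subsets of $[N]$, together with marks $\tau_1,\dots,\tau_r$ taking values in $\mathbb Z+\frac12$, such that
\begin{itemize}
\item $\tau_1(\gamma)\le\dots\le\tau_r(\gamma)$ for every colour $\gamma$;
\item no canonical $t$-set is both backward-homogeneous for each of the first $r_-$ marks and forward-homogeneous for each of the last $r_+$ marks.
\end{itemize}
We call these two groups the \emph{backward} and the \emph{forward marks}.
\end{definition}

Reflecting the line turns an $(r_-,r_+,t)$-obstruction into an $(r_+,r_-,t)$-obstruction. A $k$-uniform $(0,0,t)$-obstruction on $N$ vertices shows that $\ER^{(k)}(t)>N$. The \emph{left end} and the \emph{right end} of a block $B$ are the numbers $\min B-\frac12$ and $\max B+\frac12$.

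\subsection{Stepping up}

In the usual stepping-up construction, the colour of an edge depends only on the values of $\delta$ on its consecutive vertices. Here the colour will also reveal a prefix of one vertex, whose length is given by the largest mark. A canonical set is then forced to be homogeneous for this mark.

\begin{proposition}\label{prop-up}
Let $t\ge j\ge2$ and $r_-,r_+\ge0$. Suppose that there are a $j$-uniform $(r_-,r_++1,t)$-obstruction and a $j$-uniform $(r_+,r_-+1,t)$-obstruction, both on $n$ vertices. Then there is a $(j+1)$-uniform $(r_-,r_+,2t+2^j)$-obstruction on $2^n$ vertices.
\end{proposition}

\begin{proof}
The vertex set is $[2]^n$. The \emph{sign sequence} of a set $x_1<x_2<\cdots$ lists the signs of the numbers $\delta(x_{i+1},x_{i+2})-\delta(x_i,x_{i+1})$, which are non-zero by \eqref{eq-delta}. The set is \emph{increasing} if all its signs are positive, \emph{decreasing} if they are all negative, and \emph{mixed} otherwise. We use disjoint sets of colours for increasing, decreasing and mixed edges.

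Let $r=r_-+r_+$, and let $\chi$ and $\tau_1,\dots,\tau_{r+1}$ form the first of the given obstructions. For an increasing edge $x_1<\dots<x_{j+1}$, let $\gamma=\chi(\{\delta(x_i,x_{i+1}):i\in[j]\})$, and give the edge the colour
$$\big(\gamma,\ B_{\tau_{r+1}(\gamma)}(x_{j+1})\big).$$
For $s\in[r]$, let $\tilde\tau_s$ be the left end of $B_{\tau_s(\gamma)}(x_{j+1})$ if $s\le r_-$, and its right end otherwise. Since $\tau_s(\gamma)\le\tau_{r+1}(\gamma)$, these numbers are determined by the new colour. They always come in the order $\tilde\tau_1\le\dots\le\tilde\tau_{r_-}\le\tilde\tau_r\le\dots\le\tilde\tau_{r_-+1}$, and we take them, in this order, as the marks of the new colour.

Changing every digit of every string reverses the order of $[2]^n$ and preserves $\delta$. To treat decreasing edges, we apply the above recipe to the second obstruction and reflect the result in this way. This again gives $r_-$ backward and $r_+$ forward marks. Finally, we colour each mixed edge by its sign sequence, and set all marks of these colours to $\frac12$.

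Suppose that a set $T$ of size $2t+2^j$ is $J$-canonical and homogeneous for all marks, in the directions required by Definition \ref{def-obstruction}. We first find an increasing or decreasing subset of $T$ of size $t+1$.

Let $j\ge3$. If $J=\emptyset$, then all edges in $T$ have the same sign sequence. Comparing the first two edges formed by consecutive vertices of $T$ shows that this sequence is constant, so $T$ has no mixed edges. If $J\ne\emptyset$, then the edges of any one colour in $T$ share a vertex, so deleting at most $2^{j-1}$ vertices destroys all mixed edges. As $j\ge3$, any two consecutive signs of the remaining set belong to a common edge. So this set is increasing or decreasing.

Let $j=2$. If $J\subseteq\{2\}$, then the sign of a triple in $T$ is determined by its middle vertex. Of the $2t+2$ vertices of $T$ other than the first and the last, some $t+1$ give the same sign, and we take these. Suppose that $J\not\subseteq\{2\}$. If $w<x<y<z$ satisfy $\delta(w,x)>\delta(x,y)<\delta(y,z)$, then $\{w,y,z\}$ and $\{x,y,z\}$ have the same colour, and so do $\{w,x,y\}$ and $\{w,x,z\}$. Inside $T$ this would force $1,3\notin J$. Hence in the sign sequence of $T$ all positive signs precede all negative ones, and at least half of $T$ forms an increasing or a decreasing set.

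By symmetry, we may assume that $T$ contains an increasing set $x_1<\dots<x_{t+1}$. Let $\delta_i=\delta(x_i,x_{i+1})$, so that $\delta_1<\dots<\delta_t$ and $\delta(x_i,x_l)=\delta_i$ for $i<l$. Put $\Delta=\{\delta_1,\dots,\delta_t\}$, and write $\gamma_e=\chi(\delta_e)$ for $j$-sets $e\subseteq[t]$. For $e<l\le t+1$, the edge $x_e\cup\{x_l\}$ has colour $(\gamma_e,B_{\tau_{r+1}(\gamma_e)}(x_l))$. We now read off the properties of $\Delta$.
\begin{itemize}
\item The edges $x_e\cup\{x_{t+1}\}$ and $x_{e'}\cup\{x_{t+1}\}$ have the same colour if and only if $\gamma_e=\gamma_{e'}$. So $\Delta$ is $(J\cap[j])$-canonical.
\item For $e<l\le t$, the edges $x_e\cup\{x_l\}$ and $x_e\cup\{x_{t+1}\}$ have the same colour if and only if $\delta_l>\tau_{r+1}(\gamma_e)$. This happens exactly when $j+1\notin J$, so $\Delta$ is forward-homogeneous for $\tau_{r+1}$.
\item For $r_-<s\le r$ and $e<l\le t$, the vertex $x_{t+1}$ lies below the mark $\tilde\tau_s$ of $x_e\cup\{x_l\}$ if and only if $\delta_l>\tau_s(\gamma_e)$. So $\Delta$ is forward-homogeneous for $\tau_s$.
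\item For $s\le r_-$ and $l<e$, the vertex $x_l$ lies above the mark $\tilde\tau_s$ of $x_e\cup\{x_{t+1}\}$ if and only if $\delta_l>\tau_s(\gamma_e)$. So $\Delta$ is backward-homogeneous for $\tau_s$.
\end{itemize}
This contradicts the assumption that $\chi$ and its marks form an $(r_-,r_++1,t)$-obstruction.
\end{proof}

\subsection{Marked graphs without large canonical sets}

It remains to construct $2$-uniform obstructions, for every way of splitting $k-2$ marks into backward and forward ones. We use an iterated blow-up of a random colouring. Iterated blow-ups also appear in \cite{Jiang} and \cite{GHMS}, where the number of iterations is limited by the size of the forbidden lexicographic clique. With marks we can afford many more iterations.

\begin{proposition}\label{prop-graph-lower}
Let $k\ge3$ and $t\ge6$ be integers. Let $q=t$ if $k$ is odd and $q=2$ if $k$ is even, and put $m=\lfloor q^{t/4}\rfloor$ and $d=t^{\lfloor k/2\rfloor}$. Then for all $r_-,r_+\ge0$ with $r_-+r_+=k-2$, there is a $2$-uniform $(r_-,r_+,2t+2)$-obstruction on $m^d$ vertices.
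\end{proposition}

\begin{proof}
Colour the pairs of $[m]$ with $q$ colours, uniformly and independently. On a given $t$-set, the colour of a pair is determined by its larger element with probability $q^{-\binom{t-1}2}<m^{-t}$. So we may fix a $q$-colouring $\psi$ for which this happens on no $t$-set.

Let $h=\lfloor k/2\rfloor$, and let $u_0=0$ if $k$ is odd and $u_0=1$ if $k$ is even. For $a\in[d]$ and $0\le u\le h$, write $a^{(u)}=\lceil a/t^u\rceil$. The vertex set is $[m]^d$. For a pair $x<y$ with $\delta(x,y)=a$, and for $0\le u\le h-1$, define the blocks
$$P_u(xy)=B_{(a^{(u)}-1)t^u}(y)\qquad\text{and}\qquad Q_u(xy)=B_{a^{(u)}t^u}(y).$$
For every pair they are nested in the same way, namely
\begin{equation}\label{eq-nested}
P_{h-1}\supseteq\dots\supseteq P_0\supseteq Q_0\supseteq\dots\supseteq Q_{h-1}.
\end{equation}
If $x<y<z$, $a=\delta(x,y)$ and $b=\delta(y,z)$, then
\begin{equation}\label{eq-tests}
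\begin{aligned}
z\in P_u(xy)&\iff b^{(u)}\ge a^{(u)},\\
z\in Q_u(xy)&\iff b^{(u)}>a^{(u)}\iff x\notin P_u(yz).
\end{aligned}
\end{equation}
For the last equivalence, note that $P_u(yz)$ contains $y$, and so it equals $B_{(b^{(u)}-1)t^u}(y)$.

By reflection we may assume that $r_+\ge r_-$. We define the colour of a pair $x<y$ with $\delta(x,y)=a$, and its marks, in one of two ways. Here $x_a$ and $y_a$ are the $a$-th digits of $x$ and $y$.

\emph{Case I: $r_+>r_-$.} Then $r_+\ge h$, and $r_-\le k-2-h=h-1-u_0$. Let
$$\chi(xy)=\big(a,\ \psi(x_ay_a),\ Q_{h-1}(xy)\big).$$
The right ends of $P_0,\dots,P_{h-1}$ are forward marks. There is one further mark for each $u$ with $u_0\le u\le h-2$. For the first $r_-$ such values of $u$ it is the left end of $P_u$, which is a backward mark. For the others it is the right end of $Q_u$, which is a forward mark.

\emph{Case II: $r_+=r_-$.} Then $k$ is even and $r_+=r_-=h-1$. Let
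$$\chi(xy)=\big(a,\ \psi(x_ay_a),\ P_1(xy)\big).$$
The backward marks are the left ends of $P_1,\dots,P_{h-1}$, and the forward marks are their right ends.

In both cases, \eqref{eq-nested} shows that the marks are determined by the colour, and that they always come in the same order, with the backward marks first. Suppose that a set $T=\{v_1<\dots<v_{2t+2}\}$ is $J$-canonical and homogeneous for all marks in the required directions.

Let $u_0\le u\le h-1$. We claim that, in the notation of \eqref{eq-tests}, each of the statements $b^{(u)}\ge a^{(u)}$ and $b^{(u)}>a^{(u)}$ holds either for all triples $x<y<z$ in $T$ or for none. The marks give this directly, except for the second statement when $u=h-1$ in Case I. There, $z\in Q_{h-1}(xy)$ is equivalent to $\chi(xy)=\chi(xz)$, which holds exactly when $2\notin J$. This proves the claim. Consequently, the sequence
\begin{equation}\label{eq-sequence}
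\delta(v_1,v_2)^{(u)},\ \delta(v_2,v_3)^{(u)},\ \dots,\ \delta(v_{2t+1},v_{2t+2})^{(u)}
\end{equation}
is constant or strictly monotone.

For $u=h$ the sequence \eqref{eq-sequence} is constant, since $d=t^h$. If it is constant for $u+1$, then for $u$ it takes at most $t$ values, so it cannot be strictly monotone. By downward induction it is constant for $u=u_0$. By \eqref{eq-delta}, the value $\delta(x,y)^{(u_0)}$ is therefore the same for all pairs in $T$. So on these pairs $\delta$ is constant if $k$ is odd, and takes at most $t$ values if $k$ is even. Either way, the first two entries of $\chi$ take at most $2t$ joint values on $T$. For the $2t+1$ pairs containing $v_{2t+2}$, these entries determine the colour. Two of these pairs have the same colour, and hence $1\notin J$.

We now show that $\delta$ is constant on $T$ for even $k$ as well. In Case II, the block $P_1$ is the same for all pairs in $T$, so $T$ spans at most $2t$ colours. This rules out $J=\{2\}$, so $T$ is monochromatic and $\delta$ is constant. In Case I, the right end of $P_0$ is a mark, so $b\ge a$ holds for all triples in $T$ or for none. The latter would give $2t+1$ different values of $\delta$, so $b\ge a$ always holds. On the other hand, $1\notin J$ gives $\chi(xz)=\chi(yz)$, and thus $\min\{a,b\}=\delta(x,z)=b$. Hence $a=b$ for all triples, and $\delta$ is constant.

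Let $a$ be the common value of $\delta$ on $T$. The $a$-th digits of $v_1,\dots,v_{2t+2}$ are strictly increasing. Since $1\notin J$, the $\psi$-colour of a pair of these digits is determined by the larger one. This contradicts the choice of $\psi$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm-main} and \ref{thm-marked}]
For large $t$, the number of vertices in Proposition \ref{prop-graph-lower} satisfies $m^d\ge2^{f_k(t)/5}$. Taking $r_-=0$ gives $\ER^{(2)}(2t+2,k-2)>2^{f_k(t)/5}$.

Let $t_2=2t+2$ and $t_{j+1}=2t_j+2^j$. By Proposition \ref{prop-up} and induction on $j=2,\dots,k$, whenever $r_-+r_+=k-j$ there is a $j$-uniform $(r_-,r_+,t_j)$-obstruction on $\tw_{j-2}(m^d)$ vertices. For $j=k$ we get
$$\ER^{(k)}(t_k)>\tw_{k-1}\big(f_k(t)/5\big).$$
We have $t_k=O_k(t)$, and multiplying $t$ by a constant changes $f_k(t)$ by at most a constant factor. Both lower bounds follow by monotonicity in $t$.
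\end{proof}

\section{Concluding remarks}\label{sec-concl}

Graphs are now the only uniformity $k\ge2$ for which the top of the tower is not known up to a constant factor, and we have not improved either bound in \eqref{eq-graphs}. In the proof of Proposition \ref{prop-graph-upper}, the assumption $k\ge3$ is needed only to absorb the time $O(t^2\log t)$ spent on popular steps. For $k=2$ these steps dominate, and running the proof with $g_0=G$ recovers the bound of Lefmann and R\"odl. It is natural to ask whether the formula for even $k$ extends to this case.

\begin{question}
Is it true that $\ER^{(2)}(t)=2^{\Theta(t^2)}$?
\end{question}

A positive answer would imply that the $(t-2)$-colour Ramsey number of $K_t$ is $2^{O(t^2)}$, which is well beyond the known upper bounds for multicolour Ramsey numbers.

The authors of \cite{GHMS} suggest studying off-diagonal Erd\H{o}s-Rado numbers of hypergraphs, where each pattern $J\subseteq[k]$ has its own target size. The proof of Proposition \ref{prop-down} shows that each position $i\ge3$ corresponds to one mark, whose outcome decides whether $i\in J$. Marked colourings of graphs therefore seem to be a natural setting for this problem too.

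Finally, we have followed Erd\H{o}s and Rado in fixing the order of the vertices. One could instead accept any set that is canonical under some ordering of its elements, as is done for graphs in \cite{GHMS}. Our upper bound applies to this variant as well, but the proof of the lower bound uses the given order. It would be interesting to know whether the answer remains the same.

\end{document}
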